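# The hydrodynamic limit of interacting Brownian particles in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Brownian particles with a short-range pair interaction converge, under diffusive scaling, to the solution of $\partial_t\rho=\Delta P(\rho)$, where $P$ is the thermodynamic pressure. The result holds in every dimension $d\ge2$, at every density and positive temperature, whether or not there are phase transitions. It covers smooth radial repulsive potentials, hypersingular Riesz potentials and the Lennard-Jones potential. The initial law needs only a limiting profile and an entropy bound of the order of the volume. Varadhan proved such a theorem for $d=1$ in 1991. For $d\ge2$ the limit was known only conditionally, or for smooth solutions in the one-phase regime.

## 1. Introduction

### 1.1 The theorem

Let $d\ge2$. Let $V\in C^2(0,\infty)$ satisfy, for some $\alpha>0$,
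$$|V(r)|+r|V'(r)|+r^2|V''(r)|=o(r^{-d-\alpha})\qquad(r\to\infty).\tag{1}$$
We assume one of the following.

* **(A) Soft repulsion.** The function $V(|x|)$ is $C^2$ on $\mathbb R^d$, $V'\le0$, and $V(0)>0$.
* **(B) Singular core.** For some $s>d$ and all small $r$, we have $-rV'(r)\ge cr^{-s}$ and $r^2|V''(r)|\le Cr^{-s}$. No sign condition is imposed elsewhere.

Class (A) contains $e^{-r^2}$. Class (B) contains $r^{-s}$ for $s>d$, and $r^{-12}-r^{-6}$ for $d\le5$. The inverse temperature is absorbed in $V$.

Let $L$ be a large integer, $\mathbb T_L=\mathbb R^d/L\mathbb Z^d$, and $1\le N=N_L\le C_0L^d$. For $X=(x_1,\dots,x_N)\in\mathbb T_L^N$ set
$$H(X)=\sum_{i<j}\sum_{m\in L\mathbb Z^d}V(|x_i-x_j+m|).$$
Let $\mu$ be the probability measure proportional to $e^{-H}dX$. Given a drift $b\in C^1([0,T]\times\mathbb T_1;\mathbb R^d)$ and independent Brownian motions $\xi_i$, consider
$$dx_i=-L^2\nabla_iH\,dt+L\,b(t,x_i/L)\,dt+\sqrt2\,L\,d\xi_i,\qquad \pi^L_t=L^{-d}\sum_i\delta_{x_i(t)/L}.$$

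To define the pressure, put
$$H^\circ(Y)=\sum_{i<j}V(|y_i-y_j|),\qquad Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-H^\circ}dY .$$
Our potentials are tempered, lower regular and superstable (see Lemma 3). We use two classical facts about such potentials [9, Chapter 3], [10].

* **(T1)** Let $\Lambda$ run through dilates of a fixed ellipsoid, with $|\Lambda|\to\infty$ and $n/|\Lambda|\to\rho\in[0,\infty)$. Then $-|\Lambda|^{-1}\log Z(\Lambda,n)\to\mathcal F(\rho)$. The limit does not depend on the ellipsoid. It is convex and continuous, and $\mathcal F(0)=0$.
* **(T2)** $\mathcal F$ is differentiable on $(0,\infty)$. The pressure $P(\rho)=\rho\mathcal F'(\rho)-\mathcal F(\rho)$, with $P(0)=0$, is continuous and nondecreasing.

A first-order phase transition corresponds to an interval on which $P$ is constant.

A *weak solution* of
$$\partial_t\rho=\Delta P(\rho)-\operatorname{div}(\rho b)\tag{2}$$
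is a nonnegative distributional solution, weakly continuous in time, with $\rho\in L^\infty(0,T;L^2(\mathbb T_1))$ and $P(\rho)\in L^1((0,T)\times\mathbb T_1)$.

**Theorem 1.** *Assume (1) and either (A) or (B). Suppose that the law of $X_0$ has relative entropy at most $C_0L^d$ with respect to $\mu$. Suppose that $\pi_0^L$ converges weakly, in probability, to a deterministic measure $\rho_0\,dx$. Then (2) has exactly one weak solution with initial value $\rho_0$, and for every $\phi\in C(\mathbb T_1)$,*
$$\sup_{t\le T}\Big|\int\phi\,d\pi^L_t-\int\phi\,\rho_t\,dx\Big|\longrightarrow0\quad\text{in probability.}$$

### 1.2 Previous results and what is new

* Varadhan [14] proved the limit for $d=1$ and compactly supported repulsive potentials, using the entropy method of [7]. Uchiyama [12] allowed more general initial laws, again for $d=1$.
* Buttà and Lebowitz [1] treated positive superstable short-range potentials in all dimensions by Yau's relative entropy method [15]. That method needs a smooth solution, initial data close to local equilibrium, and densities in the one-phase region.
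* Uchiyama [13] treated a broad class of potentials for $d\ge2$, including potentials with an attractive part. His derivation of the equation is conditional on an unproved a priori hypothesis on the evolution. The review [6] records this hypothesis as an open problem.

Recent work concerns other regimes: moderate interactions, where each particle has a diverging number of neighbours [16], and zero temperature in dimension one [8].

To my knowledge, Theorem 1 is the first unconditional result for $d\ge2$ that holds at all densities and temperatures. It assumes neither local equilibrium at time zero, nor regularity of the solution, nor uniqueness of Gibbs states. It gives no rate of convergence and does not cover hard spheres.

### 1.3 Method

We start from the idea David, Dębiec and Perthame [4] use for the incompressible limit. They *lift the Laplacian*, that is, they test with a Newtonian potential. They then exploit the monotonicity of the pressure, so that no strong compactness of the density is needed. This suits our problem, because the density may oscillate at a phase transition. The $H^{-1}$ monotonicity of nonlinear diffusions goes back to Brezis, and Green functions also appear in [14].

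We apply the lifting both to (2) and to the particle system. The microscopic density is driven by $\operatorname{div}\operatorname{div}\sigma$, where the stress $\sigma$ is a priori bounded only in $L^1$. In Section 4 we show that the scalar
$$q=\Delta^{-1}\operatorname{div}\operatorname{div}\sigma$$
is bounded in $L^{4/3}$ and that its local averages vary slowly.

The main obstacle is that $\sigma$ might concentrate. Section 5 excludes this in two steps.

1. The bound on $q$ forces any concentrating stress to be a degenerate matrix. Here we use Monge–Ampère test functions, an idea from Serre's compensated integrability [11]; see also [5].
2. A large degenerate stress is unstable under transverse motion of single particles. This instability is incompatible with the entropy bound.

Section 6 identifies the local stress with $P(\rho)I$, and Section 7 concludes.

Unless stated otherwise, $c$ and $C$ denote positive constants independent of $L$.

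## 2. Uniqueness for the limit equation

**Proposition 2.** *Two weak solutions of (2) with the same mass satisfy*
$$\|\rho_1(t)-\rho_2(t)\|_{\dot H^{-1}}\le e^{Ct}\|\rho_1(0)-\rho_2(0)\|_{\dot H^{-1}}.$$

*Proof.* Let $j\ge0$ be an even smooth mollifier and $J=j*j$. For a weak solution $\rho$ of mass $\bar\rho$, solve $-\Delta\varphi=\rho-\bar\rho$. Then
$$\frac12\frac d{dt}\|\nabla j*\varphi\|_{L^2}^2=-\int P(\rho)(J*\rho-\bar\rho)+\int\rho\,b\cdot\nabla J*\varphi .$$
Hence $\iint P(\rho)\,J*\rho$ is bounded independently of $j$. By Fatou's lemma, $\rho P(\rho)\in L^1$.

Now let $-\Delta\varphi=\rho_1-\rho_2$ and repeat the computation for the difference. Monotonicity gives $rP(r')\le rP(r)+r'P(r')$, so
$$0\le (J*\rho_k)P(\rho_l)\le J*(\rho_kP(\rho_k))+\rho_lP(\rho_l),\qquad k,l\in\{1,2\}.$$
The right side converges in $L^1$ as $j\to\delta_0$. We may therefore remove the mollifier:
$$\frac12\frac d{dt}\|\nabla\varphi\|_{L^2}^2+\int(P(\rho_1)-P(\rho_2))(\rho_1-\rho_2)=-\int\Delta\varphi\;b\cdot\nabla\varphi .$$
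The second term on the left is nonnegative. As in [4], the right side equals
$$\int Db:\nabla\varphi\otimes\nabla\varphi-\frac12\int|\nabla\varphi|^2\operatorname{div}b .$$
Gronwall's lemma finishes the proof. ∎

## 3. Reduction to a static problem

### 3.1 Energy bounds

A *bond* $\beta=(i,j,m)$, with $i<j$ and $m\in L\mathbb Z^d$, is the segment from $x_j$ to $x_i+m$. Write $z_\beta=x_i-x_j+m$, $r_\beta=|z_\beta|$ and $\hat z_\beta=z_\beta/r_\beta$. Let $\lambda_\beta$ be the uniform probability measure on the segment, projected to $\mathbb T_L$. Set
$$w(r)=-rV'(r),\qquad U_0(r)=(1+r)^{-d-\alpha}.$$
The following notation depends on the case.

| | (A) | (B) |
|---|---|---|
| $U(r)$ | $U_0(r)$ | $(1+r^{-s})U_0(r)$ |
| $\gamma$ | $2$ | $1+s/d$ |
| $a_i$ | $1$ | $\min(1,\min_{j\ne i}\operatorname{dist}(x_i,x_j))$ |

In both cases $|V|+r|V'|+r^2|V''|+r|U'|\le CU$. Put
$$\mathcal U=N+\sum_\beta U(r_\beta),\qquad\Omega=\{X:\mathcal U(X)<\infty\}.$$
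For $k\in\mathbb Z^d$, let $n_k$ be the number of particles in $\square_k=k+[0,1)^d$. Unless stated otherwise, sums over $k$ run over one period.

**Lemma 3.** *We have*
$$\sum_kn_k^\gamma\le C\mathcal U,\qquad c\,\mathcal U-CN\le H\le C\mathcal U,\qquad\int e^{H/2}d\mu\le e^{CL^d}.$$

*Proof.* Clearly $H\le C\mathcal U$. Since $U_0$ is summable, $\sum_\beta U_0(r_\beta)\le C\sum n_k^2$.

In case (A), $V\ge0$ everywhere and $V\ge c$ near $0$. Subdividing the unit cubes gives $\sum n_k^2\le C(H+N)$. The first two claims follow.

In case (B), the balls $B(x_i,a_i/2)$ are disjoint, so $\sum_{x_i\in\square_k}a_i^d\le C$. Jensen's inequality gives
$$\sum_k n_k^\gamma\le C\sum_ia_i^{-s}\le C\mathcal U.$$
Also $V\ge cU-CU_0$, and $n^2\le\varepsilon n^\gamma+C_\varepsilon n$ because $\gamma>2$. This gives the lower bound on $H$. The same arguments in $\mathbb R^d$ prove superstability.

For the last claim, place one particle in each of $N$ small cubes of a fixed size, spaced out on a grid. This gives $\int e^{-H}\ge N!\,e^{-CN}$. On the other hand, $\int e^{-H/2}\le e^{CN}L^{dN}\le N!\,e^{CN+L^d}$. ∎

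The dynamics never leaves $\Omega$. To check this in case (B), fix $L$, and suppose that the minimal distance $r_*$ is small and attained by $x_1,x_2$. Let $v(x)=(x-x_1)/|x-x_1|$, smoothly cut off away from $x_1$, with $v(x_1)=0$. This field is bounded, and $(v(x)-v(y))\cdot(x-y)\ge-C|x-y|^2$. Therefore
$$-\sum_iv(x_i)\cdot\nabla_iH\ge cr_*^{-s-1}-C_Lr_*^{-s}.$$
Thus $|\nabla H|^2\ge c_Lr_*^{-2s-2}$, while $|\Delta H|\le C_Lr_*^{-s-2}$. The generator applied to $H$ is then bounded above, which excludes collisions.

When $b=0$, the process is reversible with respect to $\mu$.

### 3.2 Truncating the energy

Let $\mathbb P$ be the law of the process on $[0,T]$. Let $\mathbb P_{\rm eq}$ be the stationary law for $b=0$. Girsanov's theorem gives
$$\operatorname{Ent}(\mathbb P|\mathbb P_{\rm eq})\le C_0L^d+\tfrac14NT\|b\|_\infty^2\le CL^d.$$

Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply Itô's formula and Doob's inequality to $\zeta(H-ML^d)$. Since $|\nabla H|+|\Delta H|\le C\mathcal U^2$, Lemma 3 gives
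$$\mathbb P_{\rm eq}\Big(\sup_{t\le T}H(X_t)\ge ML^d+1\Big)\le CL^2\Big(\int_{H\ge ML^d}\mathcal U^8d\mu\Big)^{1/2}\le e^{(C-M/8)L^d}.$$
By the entropy inequality, this event has $\mathbb P$-probability at most $C/M$ when $M$ is large.

Let $\mathbb P'$ be $\mathbb P$ conditioned on the complementary event. **It suffices to prove Theorem 1 under $\mathbb P'$ for each large $M$.** From now on, constants may depend on $M$. We have $d\mathbb P'/d\mathbb P\le2$ and
$$\operatorname{Ent}(\mathbb P'|\mathbb P_{\rm eq})\le CL^d,\qquad\sup_{t\le T}\mathcal U(X_t)\le CL^d\quad\mathbb P'\text{-a.s.}\tag{3}$$

### 3.3 Integration by parts

Let $Q=Q_L$ be the law under $\mathbb P'$ of $(x_i(t)+y)_i$, where $t\in[0,T]$ and $y\in\mathbb T_L$ are uniform and independent of each other and of the process. Write $\mathbf E$ for its expectation and $\|\cdot\|_p$ for the norm of $L^p(Q)$. The measure $Q$ is translation invariant and has compact support in $\Omega$.

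For a vector field $B$ on $\Omega$, put $\operatorname{div}_\mu B=\operatorname{div}B-\nabla H\cdot B$.

**Lemma 4.** *We have $Q=fe^{-H}dX$ with $f\in W^{1,1}(\Omega)$. The field $u=(u_i)=\nabla f/f$ satisfies $\mathbf E|u|^2\le CL^{d-2}$. For every locally Lipschitz $B$,*
$$\mathbf E\operatorname{div}_\mu B=-\mathbf E[B\cdot u].\tag{4}$$

*Proof.* Let $B\in C^1_c(\Omega)$ and $F=\operatorname{div}_\mu B-|B|^2$. Integration by parts gives $\int Fg^2d\mu\le\int|\nabla g|^2d\mu$ for all test functions $g$. By the Feynman–Kac formula,
$$\mathbb E_{\rm eq}\exp\Big(L^2\int_0^TF(X_t)\,dt\Big)\le1.$$
The entropy inequality and (3), applied to all translates of $B$, give $\mathbf EF\le CL^{d-2}$. Optimizing over multiples of $B$ yields
$$(\mathbf E\operatorname{div}_\mu B)^2\le CL^{d-2}\,\mathbf E|B|^2.$$
The Riesz representation theorem provides $u$ with the stated bound, satisfying (4) for $B\in C_c^1$.

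This identity says that $\nabla(e^HQ)=u\,e^HQ$ in distributions. A measure whose gradient is a measure is absolutely continuous. Hence $e^HQ=f\,dX$, with $\nabla f=uf\in L^1$. Since $f$ has compact support, (4) extends to locally Lipschitz fields. ∎

By translation invariance, for every $h\ge0$,
$$\|n_k\|_\gamma\le C,\qquad\mathbf E\sum_ih(x_i)|u_i|^2\le\frac C{L^2}\int_{\mathbb T_L}h,\qquad\Big\|\sum_{x_i\in\square_k}|u_i|\Big\|_{4/3}\le\frac CL.\tag{5}$$
The last bound follows from the first two by Hölder's inequality, because the sum is at most $n_k^{1/2}(\sum_{x_i\in\square_k}|u_i|^2)^{1/2}$.

## 4. Lifting the Laplacian in the particle system

Define the Irving–Kirkwood stress and a majorant for it:
$$\Sigma=I\sum_i\delta_{x_i}+\sum_\beta w(r_\beta)\,\hat z_\beta\otimes\hat z_\beta\,\lambda_\beta,\qquad\Theta=\sum_i\delta_{x_i}+\sum_\beta U(r_\beta)\lambda_\beta .$$
Then $|\Sigma|\le C\Theta$ and $\mathbf E\Theta\le C\,dx$.

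For a smooth field $v$ on $\mathbb T_L$, put $\mathbf v=(v(x_1),\dots,v(x_N))$. Since $v(x_i)-v(x_j)=\int Dv\,z_\beta\,d\lambda_\beta$, we have
$$\operatorname{div}_\mu\mathbf v=\int Dv:d\Sigma.\tag{6}$$

**Lemma 5.** *For every smooth deterministic field $v$,*
$$\Big\|\int Dv:d\Sigma\Big\|_{4/3}\le C\Big[\big(\|v\|_{L^\infty}\|D^2v\|_{L^1}\big)^{1/2}+\frac1L\sum_k\sup_{\square_k}|v|\Big].$$

*Proof.* By homogeneity, assume that the bracket equals $1$. Put $S=\operatorname{div}_\mu\mathbf v$ and $\Gamma=\mathbf v\cdot\nabla S$. Regarding $V$ as a function on $\mathbb R^d$, we have
$$\begin{aligned}\Gamma={}&\sum_i(v\cdot\nabla\operatorname{div}v)(x_i)-\sum_\beta D^2V(z_\beta):(v(x_i)-v(x_j))^{\otimes2}\\&-\sum_\beta\nabla V(z_\beta)\cdot\big((Dv\,v)(x_i)-(Dv\,v)(x_j)\big).\end{aligned}$$
Therefore $|\Gamma|\le C\int(|Dv|^2+|v||D^2v|)\,d\Theta$. Since $\int|Dv|^2=-\int v\cdot\Delta v$, we get $\mathbf E|\Gamma|\le C$. By (5) and Minkowski's inequality, $\|\mathbf v\cdot u\|_{4/3}\le C$.

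Let $\psi(t)=t(1+t^2)^{-1/3}$. It satisfies
$$|\psi'|\le1,\qquad|\psi(t)|\le|t|^{1/3},\qquad t\psi(t)\ge|t|^{4/3}-1.$$
Taking $B=\psi(S)\mathbf v$ in (4) gives
$$\mathbf E[S\psi(S)]=-\mathbf E[\psi'(S)\Gamma]-\mathbf E[\psi(S)\,\mathbf v\cdot u].$$
Hence $\|S\|_{4/3}^{4/3}\le C+C\|S\|_{4/3}^{1/3}$, and so $\|S\|_{4/3}\le C$. ∎

Let $\eta(x)=c\exp(-\sqrt{1+|x|^2})$, normalized to have integral $1$. Let $\chi_\ell$ be the indicator of the ball $B(0,\ell)$ divided by its volume. We convolve these kernels with periodic functions and measures. Define
$$\sigma=\eta*\Sigma,\qquad\mathcal T=\Delta^{-1}\operatorname{div}\operatorname{div},\qquad q=\mathcal T\sigma,\qquad q_\ell=\chi_\ell*q,$$
where $\Delta^{-1}$ takes values in functions of mean zero.

**Proposition 6.** *There is an increasing function $\varpi$, independent of $L$ and with $\varpi(0+)=0$, such that for $1\le\ell\le L/2$,*
$$\|q(0)\|_{4/3}\le C,\qquad\|q_\ell(y)-q_\ell(0)\|_{4/3}\le C\ell^{(1-d)/2}+C\varpi(|y|/L).$$

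*Proof.* Let $\Delta G=\delta_0-L^{-d}$ on $\mathbb T_L$. By scaling from the unit torus, $|D^kG(x)|\le C\operatorname{dist}(x,0)^{2-d-k}$ for $k=1,2,3$. Scaling also gives
$$\|\nabla G\|_{L^1}\le CL,\qquad\|\nabla G(\cdot-y)-\nabla G\|_{L^1}\le L\varpi(|y|/L),$$
where $\varpi$ is the $L^1$ modulus of continuity of $\nabla G$ for $L=1$.

Put $v_0=\eta*\nabla G$. The pointwise bounds give $\|v_0\|_{L^\infty}\le C$ and $\|\chi_\ell*v_0\|_{L^\infty}\le C\ell^{1-d}$.

Also $\|D^2v_0\|_{L^1}\le C$. To see this, split $\nabla G$ with a cutoff at unit scale. Put both derivatives on $\eta$ for the inner part, and use the integrability of $|x|^{-d-1}$ for the outer part.

Finally, $\sum_k\sup_{\square_k}|\eta*g|\le C\|g\|_{L^1}$ for every periodic $g$. Apply Lemma 5 to $v_0$ and to $\chi_\ell*(v_0(\cdot-y)-v_0)$. Since $G$, $\eta$ and $\chi_\ell$ are even, the corresponding integrals are $q(0)$ and $q_\ell(y)-q_\ell(0)$. ∎

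## 5. The stress does not concentrate

**Proposition 7.** *The random matrices $\sigma(0)$ under $Q_L$ are uniformly integrable in $L$.*

The proof needs two deterministic lemmas.

### 5.1 A bounded Hessian that detects a small set

We use the periodic Monge–Ampère theory [2, 3] in the following form. Let $g$ be continuous, periodic and of mean $1$, with $0<c_1\le g\le c_2$. Then $\det D^2h=g$ has a unique convex Alexandrov solution for which $h-|y|^2/2$ is periodic with mean zero. This periodic part is bounded in some $C^{1,\tau}$, with $\tau>0$ and the bound depending only on $d,c_1,c_2$. If $g$ is Hölder continuous, then $h\in C^2$.

**Lemma 8.** *Let $0<\delta<1$, and let $K\subset\mathbb T_1$ be compact with $|K|<\delta^d$. There is $\phi\in C^2(\mathbb T_1)$ such that $\Psi=\delta I+D^2\phi$ satisfies $0\le\Psi\le I$ everywhere and $\operatorname{tr}\Psi\ge\frac12$ on $K$.*

*Proof.* Choose a smooth periodic $g>0$ with $g\ge1$ on $K$ and $\int g\le\delta^d$.

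Consider the convex $C^1$ functions $h$ for which $h-|y|^2/2$ is periodic with mean zero. They form a closed convex set in the $C^1$ topology. Put $F_h(y)=(1-\delta)y+\delta\nabla h(y)$, and map $h$ to the solution $\tilde h$ of
$$\det D^2\tilde h=c_h\,g\circ F_h,\qquad c_h=\Big(\int_{\mathbb T_1}g\circ F_h\Big)^{-1}.$$
The right side lies between two positive constants independent of $h$. The map therefore has relatively compact range. It is continuous, by uniqueness and by the stability of Alexandrov solutions under uniform limits.

Schauder's theorem gives a fixed point $h$. The corresponding right side is Hölder continuous, so $h\in C^2$.

The map $F=F_h$ is the gradient of a uniformly convex function, with $DF\ge(1-\delta)I$. It induces a diffeomorphism of the torus. Hence
$$c_h^{-1}\le(1-\delta)^{-d}\int g\le\Big(\frac\delta{1-\delta}\Big)^d.$$
So whenever $F(y)\in K$, the matrix $D^2h(y)$ has an eigenvalue at least $(1-\delta)/\delta$.

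Set $\Psi=I-(1-\delta)D(F^{-1})$. By Legendre duality, $F^{-1}$ is the gradient of $|x|^2/2$ plus a periodic $C^2$ function. Thus $\Psi$ has the required form. Its eigenvalues at $F(y)$ are
$$\frac{\delta\lambda}{1-\delta+\delta\lambda},$$
where $\lambda$ runs over the eigenvalues of $D^2h(y)$. They lie in $[0,1]$, and on $K$ one of them is at least $\frac12$. ∎

### 5.2 A degenerate stress is unstable

Let $\mathcal E=\eta*\Theta$. Define a remainder by
$$\mathcal R=\eta*\sum_i\delta_{x_i}\ \text{ in case (A)},\qquad\mathcal R=\eta*\Big(\sum_i\delta_{x_i}+\sum_\beta U_0(r_\beta)\lambda_\beta\Big)\ \text{ in case (B)}.$$
For some $\gamma_0\in(1,4/3]$,
$$|\sigma|\le C\mathcal E,\qquad\sigma+C\mathcal RI\ge0,\qquad\|\mathcal R(0)\|_{\gamma_0}\le C.\tag{7}$$
The second bound holds because $w\ge0$ in case (A) and $w\ge-CU_0$ in case (B). The third follows from (5) and Minkowski's inequality. Indeed, in case (B) the bond part of $\mathcal R(0)$ is at most
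$$C\sum_{k,k'\in\mathbb Z^d}n_kn_{k'}\,U_0(|k-k'|)\int_0^1\eta(k+t(k'-k))\,dt.$$
The coefficients are summable, and $\|n_kn_{k'}\|_{\gamma/2}\le C$ with $\gamma/2>1$.

In this subsection all fields are evaluated at the origin. Let $\eta_L$ be the periodization of $\eta$, and put $\eta_i=\eta_L(x_i)$ and $\eta_\beta=\int\eta_L\,d\lambda_\beta$. Since $|\nabla\eta_L|\le\eta_L$, an endpoint $i$ of $\beta$ satisfies
$$e^{-r_\beta}\eta_\beta\le\eta_i\le(1+r_\beta)\eta_\beta.\tag{8}$$
The $z$-derivatives of $U(|z|)$ and $w(|z|)\hat z\otimes\hat z$ are $O(U)$ in case (A) and $O(U/|z|)$ in case (B). Hence
$$\sum_ia_i\big(|\nabla_i\sigma|+|\nabla_i\mathcal E|\big)\le C\mathcal E.\tag{9}$$
For a unit vector $e$, define
$$D_e=-\sum_i\eta_ia_i^2\,(e\cdot\nabla_i)^2H.$$

**Lemma 9.** *For each $\varepsilon>0$ there are $C_1,C_2,C_3>0$ such that, for every unit vector $e$ and every configuration of distinct points,*
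$$\operatorname{tr}\sigma\le\varepsilon\mathcal E+C_1D_e+C_2\,e\cdot\sigma e+C_3\mathcal R.$$

*Proof.* Put $\kappa=V''-V'/r$. Then $(e\cdot\nabla)^2V=-w/r^2+(e\cdot\hat z)^2\kappa$. So $J_1\le D_e+J_2$, where
$$J_1=\sum_i\sum_{\beta\ni i}\eta_ia_i^2\frac{w(r_\beta)}{r_\beta^2},\qquad J_2=\sum_i\sum_{\beta\ni i}\eta_ia_i^2(e\cdot\hat z_\beta)^2|\kappa(r_\beta)|.$$

*Case (A).* By (1), $w\le\frac\varepsilon2U+C_1e^{-r}w/r^2$ for a suitable $C_1$. With (8), this gives
$$\operatorname{tr}\sigma\le d\,\mathcal R+\tfrac\varepsilon2\mathcal E+C_1J_1.$$
For $\varepsilon'>0$, the set $\{r:(1+r)|\kappa|\ge\varepsilon'U\}$ is compact in $(0,\infty)$, by (1) and because $\kappa(0+)=0$.

On this set $w>0$. Indeed, a zero of $V'$ is a maximum of $V'$, so $V''$ and $\kappa$ vanish there. Consequently $(1+r)|\kappa|\le\varepsilon'U+C_{\varepsilon'}w$ for all $r$. By (8),
$$J_2\le2\varepsilon'\mathcal E+2C_{\varepsilon'}\,e\cdot\sigma e.$$
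Take $\varepsilon'=\varepsilon/(4C_1)$.

*Case (B).* Here $a_i^2(1+r_\beta)/r_\beta^2\le2$ whenever $\beta\ni i$. Also $r^2|\kappa|\le CU$ and $w\ge cU-CU_0$. With (8), these give
$$J_2\le C\,e\cdot\sigma e+C'\mathcal R,\qquad J_1\ge c\sum_i\eta_ia_i^{-s}-C\mathcal R.$$
For the second bound, keep in the $cU$ term only the shortest bond at each particle with $a_i<1$. Particles with $a_i=1$ are absorbed in $\mathcal R$.

For fixed $i$, the particles $j$ with $a_j\ge a_i$ are $a_i$-separated. Since $s>d$,
$$\sum_{j\ne i:\ a_j\ge a_i}\operatorname{dist}(x_i,x_j)^{-s}\le Ca_i^{-s}.$$
Assign each bond of length at most $1$ to the endpoint with the smaller value of $a$. Longer bonds satisfy $U\le2U_0$. We obtain
$$\operatorname{tr}\sigma\le C\mathcal E\le C\sum_i\eta_ia_i^{-s}+C\mathcal R\le CJ_1+C'\mathcal R.$$
Now use $J_1\le D_e+J_2$ and the bound on $J_2$. ∎

### 5.3 Proof of Proposition 7

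Suppose the proposition fails. For each fixed $L$ the stress is bounded. So, along a subsequence $L\to\infty$, there are $K_L\to\infty$ with
$$\mathbf E\big[|\sigma|\mathbf 1_{\mathcal E\ge2K_L}\big]\ge c>0.$$
Fix a smooth $\theta:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define measures on a fixed compact set of symmetric matrices by
$$\int g\,d\nu_L=\mathbf E\big[\mathcal E\,\theta(\mathcal E/K_L)^2\,g(\sigma/\mathcal E)\big].$$
Their masses are bounded. A subsequence converges weakly to a measure $\nu$ with $\int|A|\,d\nu(A)>0$. We will show that $\nu$ is supported at $0$, which is a contradiction.

By (7) and Markov's inequality,
$$\mathbf E\big[(1+\mathcal R)\mathbf 1_{\mathcal E\ge K_L}\big]\to0.\tag{10}$$

**Step 1: $\lambda_{\min}(A)=0$ on the support of $\nu$.** Write $\langle\cdot\rangle$ for the spatial average over $\mathbb T_L$, and fix $\delta\in(0,1)$. By (3), the set $\{x:\mathcal E(x)\ge K_L\}$ almost surely has volume fraction at most $C/K_L$. For large $L$ this is less than $\delta^d$.

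For a fixed configuration, apply Lemma 8 to this set after rescaling. Put $\sigma^+=\sigma+C\mathcal RI\ge0$. Since $\langle\sigma:D^2\phi\rangle=\langle q\Delta\phi\rangle$ and $\langle q\rangle=0$,
$$\tfrac12\big\langle\mathbf 1_{\mathcal E\ge K_L}\lambda_{\min}(\sigma^+)\big\rangle\le\langle\sigma^+:\Psi\rangle=\delta\langle\operatorname{tr}\sigma\rangle+\big\langle(q+C\mathcal R)\operatorname{tr}\Psi\big\rangle.$$
We have $0\le\operatorname{tr}\Psi\le d$ and $\langle\operatorname{tr}\Psi\rangle=d\delta$. Hölder's inequality therefore gives
$$\big\langle\mathbf 1_{\mathcal E\ge K_L}\lambda_{\min}(\sigma^+)\big\rangle\le C\delta+C\delta^{1-1/\gamma_0}\big\langle(|q|+\mathcal R)^{\gamma_0}\big\rangle^{1/\gamma_0}.$$
This inequality no longer involves $\Psi$, so no measurable selection is needed.

Take expectations, and use translation invariance, Proposition 6, (7) and (10). We obtain
$$\int|\lambda_{\min}(A)|\,d\nu\le C\delta^{1-1/\gamma_0}.$$
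Let $\delta\to0$.

**Step 2: a stability inequality.** Fix a unit vector $e$ and a smooth function $g$ on symmetric matrices. Put
$$\Phi=\theta(\mathcal E/K_L)\,g(\sigma/\mathcal E),\qquad h_i=\Phi\,a_i\sqrt{\eta_i},\qquad\partial_i=e\cdot\nabla_i.$$
Apply (4) to the field whose $i$-th component is $h_i^2(\partial_iH)e$ and whose other components vanish. This gives
$$\begin{aligned}-\mathbf E[h_i^2\partial_i^2H]&=\mathbf E\big[h_i\partial_iH\,(2\partial_ih_i+h_i\,e\cdot u_i)-(h_i\partial_iH)^2\big]\\&\le\tfrac14\mathbf E(2\partial_ih_i+h_i\,e\cdot u_i)^2.\end{aligned}$$
By (9), $\sum_ia_i|\nabla_i\Phi|\le C_g\mathbf 1_{\mathcal E\ge K_L}$. Also $a_i\le1$, $|\nabla_ia_i|\le1$ and $|\nabla_i\eta_i|\le\eta_i\le C$. Hence
$$\sum_i|\partial_ih_i|^2\le C_g(1+\mathcal R)\mathbf 1_{\mathcal E\ge K_L}.$$
By (5), $\mathbf E\sum_ih_i^2|u_i|^2\le C_gL^{-2}$. Summing over $i$ and using (10), we get
$$\limsup_{L\to\infty}\mathbf E[\Phi^2D_e]\le0.$$

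**Step 3: conclusion.** Multiply the inequality of Lemma 9 by $\Phi^2$ and take expectations. Step 2 and (10) give
$$\int g(A)^2\big(\operatorname{tr}A-\varepsilon-C_2\,e\cdot Ae\big)\,d\nu(A)\le0.$$
Since $g$ is arbitrary, every $A$ in the support of $\nu$ satisfies
$$\operatorname{tr}A\le\varepsilon+C_2(\varepsilon)\,e\cdot Ae$$
for all $\varepsilon>0$ and all unit vectors $e$.

By Step 1, $A$ is positive semidefinite and has a nontrivial kernel. Choose $e$ in the kernel and let $\varepsilon\to0$. Then $\operatorname{tr}A\le0$, so $A=0$. ∎

## 6. The local equation of state

The next statement combines the one-block estimate with the virial theorem; compare [13, 14]. The proof uses the classical device of deforming the container.

**Proposition 10.** *Let $\Lambda$ be the open ball $B(0,\ell)$, and let $n$ be the number of particles in it. For every $\varepsilon>0$,*
$$\lim_{\ell\to\infty}\limsup_{L\to\infty}Q\Big(\Big|\frac{\Sigma(\Lambda)}{|\Lambda|}-P\Big(\frac n{|\Lambda|}\Big)I\Big|>\varepsilon\Big)=0.$$

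*Proof.* For $Y\in\Lambda^n$, put $z_{ij}=y_i-y_j$ and
$$S^\circ(Y)=nI+\sum_{i<j}w(|z_{ij}|)\,\hat z_{ij}\otimes\hat z_{ij},\qquad\mathcal U^\circ(Y)=n+\sum_{i<j}U(|z_{ij}|).$$
Fix $K$ and a symmetric matrix $A$. Let $\Lambda'=(1-1/\log\ell)\Lambda$, and define
$$\mathcal B_n=\Big\{Y\in\Lambda^n:\ \mathcal U^\circ(Y)\le K|\Lambda|,\ \ A:\Big(\frac{S^\circ(Y)}{|\Lambda|}-P\Big(\frac n{|\Lambda|}\Big)I\Big)\ge\varepsilon\Big\}.$$
This set is empty unless $1\le n\le K|\Lambda|$.

**Step 1: an equilibrium estimate.** We claim that there is $c>0$ such that, for all large $\ell$ and all $n$,
$$\int_{\mathcal B_n}e^{-H^\circ}\le e^{-c|\Lambda|}\int_{(\Lambda')^n}e^{-H^\circ}.\tag{11}$$
By compactness, it suffices to prove exponential decay of the ratio along sequences with $n/|\Lambda|\to\rho\in[0,K]$.

For $0<t\le1$, Taylor's formula gives
$$nt\operatorname{tr}A-H^\circ(e^{tA}Y)\ge-H^\circ(Y)+tA:S^\circ(Y)-Ct^2\,\mathcal U^\circ(Y).$$
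Changing variables, we obtain
$$Z(e^{tA}\Lambda,n)\ge\exp\Big(|\Lambda|\big[tP(n/|\Lambda|)\operatorname{tr}A+t\varepsilon-CKt^2\big]\Big)\frac1{n!}\int_{\mathcal B_n}e^{-H^\circ}.$$
By (T1) and (T2),
$$\frac{\log Z(e^{tA}\Lambda,n)}{|\Lambda|}\longrightarrow-e^{t\operatorname{tr}A}\mathcal F(\rho e^{-t\operatorname{tr}A})=-\mathcal F(\rho)+tP(\rho)\operatorname{tr}A+o(t).$$
This also holds for $\rho=0$. Moreover, $|\Lambda|^{-1}\log Z(\Lambda',n)\to-\mathcal F(\rho)$. Choosing $t$ small proves (11).

**Step 2: boundary terms.** Take $L\gg\ell$. Split the configuration into $Y$, inside $\Lambda$, and $\omega$, outside. Write
$$H=H^\circ(Y)+W(Y,\omega)+H(\omega).$$
Here $W$ also contains the bonds between particles of $Y$ that wind around the torus. These contribute $O(n^2L^{-d-\alpha})$.

Lift all bonds periodically to $\mathbb R^d$, and set
$$\mathcal W=\sum_{\beta\not\subset\Lambda}U(r_\beta)\big(\lambda_\beta(\Lambda)+\#\{\text{endpoints of }\beta\text{ in }\Lambda\}\big).$$
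Then $|W|+|\Sigma(\Lambda)-S^\circ(Y)|\le C\mathcal W$.

A point of $\Lambda$ on such a bond lies within distance $r_\beta$ of $\partial\Lambda$. Translation invariance therefore gives, with the sum over bonds of the torus,
$$\frac{\mathbf E\mathcal W}{|\Lambda|}\le CL^{-d}\,\mathbf E\sum_\beta U(r_\beta)\min(1,r_\beta/\ell)\le C(\ell^{-1/2}+\ell^{-\alpha/2}).$$
For the last bound, split at $r_\beta=\sqrt\ell$ and use $\sum_{r_\beta>R}U(r_\beta)\le CR^{-\alpha}\sum_kn_k^2$ for $R\ge1$.

Let $\Xi(\omega)=\sum|x|^{-d-\alpha}$, summed over all lifts of the particles of $\omega$. Then $\mathbf E\,\Xi\le C\ell^{-\alpha}$. Also $\mathcal U^\circ(Y)\le\Theta(\Lambda)$. So the event
$$\mathcal G=\big\{\mathcal U^\circ(Y)\le K|\Lambda|,\ \ \mathcal W\le|\Lambda|/\log\ell,\ \ \Xi\le\ell^{-\alpha/2}\big\}$$
has probability at least $1-C/K-o(1)$ as $\ell\to\infty$, uniformly in large $L$.

If $y\in\Lambda'$ and $|x|\ge\ell$, then $|x-y|\ge|x|/\log\ell$. Hence, for large $\ell$ and then large $L$,
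$$|W(\cdot,\omega)|\le|\Lambda|/\log\ell\ \text{ on }(\Lambda')^n,\quad\text{whenever }n\le K|\Lambda|\text{ and }\Xi(\omega)\le\ell^{-\alpha/2}.\tag{12}$$

**Step 3: transfer to $Q$.** Fix a large $\ell$ and a small $\tau>0$. Since $d\ge2$, the open set $\{Y\in\Lambda^n:\mathcal U^\circ(Y)<\infty\}$ is connected. For each $1\le n\le K|\Lambda|$, choose a smooth, connected, relatively compact subdomain $\mathcal O_n$ with two properties:

* it contains the compact set $\{\mathcal U^\circ\le K|\Lambda|,\ \max_i|y_i|\le\ell-\tau\}$;
* it contains at least half of the $e^{-H^\circ}$-mass of $(\Lambda')^n$.

Suppose $\Xi(\omega)\le\ell^{-\alpha/2}$. Then $H^\circ+W(\cdot,\omega)$ is bounded on $\mathcal O_n$, uniformly in $\omega$ and $L$. So the probability measure $\mu_\omega\propto\mathbf 1_{\mathcal O_n}e^{-H^\circ-W}dY$ satisfies an $L^1$ Poincaré inequality, with a constant $C_{\ell,\tau,K}$ independent of $\omega$ and $L$.

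Let $\mathcal A_\omega$ be the set of $Y\in\mathcal B_n\cap\mathcal O_n$ for which $\mathcal G$ holds. By (11) and (12),
$$\mu_\omega(\mathcal A_\omega)\le\epsilon_\ell:=2\exp(-c|\Lambda|+C|\Lambda|/\log\ell).$$
For the density $f$ of Lemma 4 and almost every such $\omega$, the Poincaré inequality gives
$$\int_{\mathcal A_\omega}f\,d\mu_\omega\le\epsilon_\ell\int f\,d\mu_\omega+C_{\ell,\tau,K}\int|\nabla_Yf|\,d\mu_\omega.$$
Undo the normalization, integrate against $e^{-H(\omega)}d\omega$, and sum over the possible sets of labels inside $\Lambda$. The result is
$$Q(\mathcal G\cap\{Y\in\mathcal B_n\})\le\epsilon_\ell+C_{\ell,\tau,K}\,\mathbf E\sum_{x_i\in\Lambda}|u_i|+C\ell^{d-1}\tau.$$
The last term bounds the probability that a particle lies within distance $\tau$ of $\partial\Lambda$. By (5), the middle term tends to $0$ as $L\to\infty$.

Let $L\to\infty$, $\tau\to0$, $\ell\to\infty$ and $K\to\infty$, in this order. Finally, let $A$ range over a basis of the symmetric matrices and their negatives. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

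## 7. Proof of Theorem 1

Put
$$\rho_\ell=\chi_\ell*\sum_i\delta_{x_i},\qquad\sigma_\ell=\chi_\ell*\sigma,\qquad p_\ell=\tfrac1d\operatorname{tr}\sigma_\ell.$$
Fields without an argument are evaluated at $0$. Limits are taken in the order $L\to\infty$, $\ell\to\infty$, $\delta\to0$, $K\to\infty$, with upper limits at the intermediate stages.

**Step 1: the pressure varies slowly.** By Proposition 7 and translation invariance, the averages $\sigma_\ell$ are uniformly integrable in $(\ell,L)$. Moreover,
$$\mathbf E|\sigma_\ell-\chi_\ell*\Sigma|\le C\|\eta*\chi_\ell-\chi_\ell\|_{L^1}\le C/\ell.$$
Proposition 10 therefore gives
$$\mathbf E|\sigma_\ell-p_\ell I|\to0,\qquad p_\ell-P(\rho_\ell)\to0\ \text{ in probability}.\tag{13}$$

As functions on $\mathbb T_L$,
$$q_\ell-p_\ell+\langle p_\ell\rangle=\mathcal T(\sigma_\ell-p_\ell I).$$
The operator $\mathcal T$ is a sum of second-order Riesz transforms. It is of weak type $(1,1)$, with a constant independent of $L$ by scaling. By (13) and translation invariance, the left side tends to $0$ in probability at each point.

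The constant $\langle p_\ell\rangle$ cancels when we take differences. Proposition 6 and uniform integrability now give
$$\sup_{|y|\le\delta L}\mathbf E|p_\ell(y)-p_\ell(0)|\to0.\tag{14}$$

**Step 2: monotonicity replaces compactness of the density.** Fix $\varepsilon>0$. Call $y\in B(0,\delta L)$ *good* if $|P(\rho_\ell(y))-p_\ell(0)|\le\varepsilon$. By (13) and (14), the fraction of points that are not good tends to $0$ in mean.

Let $\hat\rho$ be the average of $\rho_\ell$ over the good points. It is defined with probability tending to $1$. We have $\|\rho_\ell\|_2\le C$ and
$$\mathbf E|\chi_{\delta L}*\rho_\ell-\rho_{\delta L}|\le C\ell/(\delta L).$$
By the Cauchy–Schwarz inequality, the points that are not good contribute $o(1)$ in mean to $\chi_{\delta L}*\rho_\ell$. Hence $\hat\rho-\rho_{\delta L}\to0$ in probability.

Since $P$ is monotone, the set $\{r:|P(r)-p_\ell(0)|\le\varepsilon\}$ is an interval. It therefore contains $\hat\rho$. The function $P$ is continuous, the variables $\rho_{\delta L}$ are tight, and $\varepsilon$ is arbitrary. So $p_\ell-P(\rho_{\delta L})\to0$ in probability.

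Write $P_K=\min(P,K)$. Using (13) and uniform integrability again, we obtain
$$\mathbf E|\sigma_\ell-P_K(\rho_{\delta L})I|\to0,\qquad\limsup_{\delta\to0}\limsup_{L\to\infty}\mathbf EP_K(\rho_{\delta L})\le C,\tag{15}$$
with $C$ independent of $K$.

**Step 3: limit points are weak solutions.** For $\phi\in C^\infty(\mathbb T_1)$, Itô's formula and (6) give
$$\int\phi\,d(\pi^L_t-\pi^L_0)=\int_0^t\Big[L^{-d}\int D^2\phi(x/L):d\Sigma+\int b\cdot\nabla\phi\,d\pi^L\Big]dt'+\mathcal M_t.$$
Under $\mathbb P$, the process $\mathcal M$ is a martingale with quadratic variation $O(L^{-d})$. Since $d\mathbb P'/d\mathbb P\le2$, we have $\mathbb E'\sup_t|\mathcal M_t|\to0$.

By (3), the bracket is bounded under $\mathbb P'$. Hence $(\pi^L)$ is tight in the space of weakly continuous measure-valued paths. By Lemma 3 and (3), $\sum_kn_k^2\le CL^d$ at all times. So every limit law is carried by paths $\rho_t\,dx$ that start from $\rho_0$ and satisfy $\sup_t\|\rho_t\|_{L^2}\le C$.

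Replacing $\Sigma$ by $\sigma_\ell\,dx$ in Itô's formula costs $O(\ell/L)$. By the definition of $Q$, replacing $\sigma_\ell$ by $P_K(\rho_{\delta L})I$ then costs at most $C\,\mathbf E|\sigma_\ell-P_K(\rho_{\delta L})I|$ in $\mathbb E'\sup_t|\cdot|$.

We have $\rho_{\delta L}(Lx)=(\chi_\delta*\pi^L)(x)$, and $\pi\mapsto\chi_\delta*\pi$ is continuous from weak convergence of measures to $L^1$. By (15), every limit law therefore satisfies
$$\lim_{K\to\infty}\limsup_{\delta\to0}\mathbb E\sup_{t\le T}\Big|\int\phi(\rho_t-\rho_0)-\int_0^t\!\!\int\big[P_K(\chi_\delta*\rho)\Delta\phi+\rho\,b\cdot\nabla\phi\big]\Big|=0.$$
As $\delta\to0$, $\chi_\delta*\rho\to\rho$ almost everywhere. The second bound in (15) and monotone convergence give $\mathbb E\iint P(\rho)\le C$. We can thus let $\delta\to0$ and then $K\to\infty$ inside the expectation. Using a countable dense set of test functions, we conclude that $\rho$ is almost surely a weak solution of (2).

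**Step 4: conclusion.** In particular, a weak solution with initial value $\rho_0$ exists. By Proposition 2 it is unique, so it does not depend on the subsequence or on $M$. Hence $\pi^L$ converges to it in $\mathbb P'$-probability, uniformly in time. The event discarded in Section 3.2 has $\mathbb P$-probability at most $C/M$, with $C$ independent of $M$. Letting $M\to\infty$ proves Theorem 1. ∎
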